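\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}

\begin{document}

\title[The short-range decay rate is sharp]{The short-range decay rate is sharp for Schr\"odinger operators on $\Z^d$, $d\ge4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the discrete Schr\"odinger operator on $\Z^d$, $d\ge 4$, we prove that the critical power of decay for the stability of absolutely continuous spectrum equals $1$. For every $\gamma<1$, a generic potential of size $o(|x|^{-\gamma})$ produces no absolutely continuous spectrum at all. If $d\ge5$, the same is true for Coulomb decay times a power of the logarithm. It follows that the critical exponent in the $\ell^p$ scale is $p=d$.
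\end{abstract}

\maketitle

\section{Lattice Schr\"odinger operators, slow decay, and time reversal}

Let $V:\Z^d\to\R$ tend to zero at infinity, and define on $\ell^2(\Z^d)$
\[
H_V=H_0+V,\qquad (H_0\psi)(x)=\sum_{|e|=1}\psi(x+e).
\]
The symbol of $H_0$ is $\omega(k)=2\sum_j\cos k_j$, $k\in\T^d$, and the essential spectrum of $H_V$ is $[-2d,2d]$. We ask how fast $V$ must decay for the absolutely continuous (a.c.) spectrum to survive.

One sufficient condition is classical. If $\widehat\psi$ is smooth and supported where $\det\omega''\ne0$, then stationary phase and H\"older's inequality give
\[
\|Ve^{-itH_0}\psi\|_2\le C\|V\|_p|t|^{-d/p},\qquad p\ge2 .
\]
By Cook's criterion \cite{RS}, for $d\ge3$ the wave operators exist, and the a.c. spectrum is $[-2d,2d]$, whenever $V\in\ell^p$ with $p<d$. This includes the short-range case $\gamma>1$ of the bound
\begin{equation}\label{decay}
|V(x)|\le C(1+|x|)^{-\gamma}.
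\end{equation}

In dimension one much less is needed: square summability is enough \cite{DK,KS}, and the critical exponent in \eqref{decay} is $\frac12$ \cite{KLS}. Simon \cite{S2} conjectured that on $\R^d$ the right condition is $\int V^2|x|^{1-d}dx<\infty$; see the survey \cite{D2}. The corresponding problem on $\Z^d$ is mentioned in \cite{D1}, where its analogue on the Cayley tree is proved. It predicts stability for $\gamma>\frac12$ and for $p<2d$. Bourgain \cite{B} obtained a.c. spectrum for random potentials on $\Z^2$ with $\gamma>\frac12$. Recently, Becker and Yang \cite{BY} disproved the conjecture on $\R^d$, even under a stronger weighted $L^2$ condition. They use lenses and widely separated annuli, and they reach high dimensions through tensor sums of operators in dimensions two and three. A tensor sum cannot satisfy \eqref{decay}, and the lattice has no rotational symmetry. Here we determine the critical exponents on $\Z^d$ for all $d\ge4$.\medskip

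\noindent{\it Notation.} We put $\hat x=x/|x|$. For symmetric matrices, $A[y]=Ay\cdot y$ and $A:B=\operatorname{tr}AB$. The relation $a\sim b$ means $C^{-1}b\le a\le Cb$. We fix a smooth nondecreasing function $h$ with $h=0$ on $(-\infty,\frac13]$ and $h=1$ on $[\frac23,\infty)$. For a weight $\sigma>0$ on $\Z^d$, let $X_\sigma$ be the Banach space of real $V$ with $V/\sigma\to0$, normed by $\|V\|_\sigma=\sup|V|/\sigma$.\medskip

The two questions below ask whether the classical exponents can be improved at all.\medskip

\noindent{\bf Q1} (pointwise decay). {\it Is there $\gamma<1$ such that \eqref{decay} forces $H_V$ to have some a.c. spectrum?}\medskip

\noindent{\bf Q2} (summability). {\it Is there $p>d$ such that $V\in\ell^p(\Z^d)$ does so?}\medskip

Throughout the paper, $\sigma$ is one of the weights
\begin{equation}\label{weights}
\begin{aligned}
\sigma(x)&=(1+|x|)^{-\gamma},&& 0<\gamma<1,\quad d\ge4,\\
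\sigma(x)&=(1+|x|)^{-1}\log^{p_1}(2+|x|),&& d\ge5,
\end{aligned}
\end{equation}
where $p_1$ is a sufficiently large absolute constant.

\begin{theorem}\label{main}
For a dense $G_\delta$ set of $V\in X_\sigma$, the operator $H_V$ has no a.c. spectrum, and its spectrum in $(-2d,2d)$ is purely singular continuous. In particular, the answer to Q1 and to Q2 is no for every $d\ge4$.
\end{theorem}

\noindent{\bf Remark.} The theorem does not cover the endpoints $\gamma=1$ and $p=d$, or the dimensions $d=2,3$.\medskip

We derive Theorem \ref{main} from a dynamical statement: a static potential that is small in $X_\sigma$ can send any given scattering state back to where it came from.

\begin{theorem}\label{echo}
Let $V_0$ be real and finitely supported, let $\psi$ belong to the a.c. subspace of $H_{V_0}$, and let $\delta>0$. There are $\tau\ge1$ and a real finitely supported $V$ such that $\|V\|_\sigma\le\delta$ and
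\[
\|e^{-2i\tau H_{V_0+V}}\psi-\overline\psi\|\le\delta .
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mu$ be the spectral measure of a vector $\psi$ for $H_V$, and put
\[
\mathcal I(\psi,V)=\int_{-2d}^{2d}\sqrt{\mu'(E)}\,dE=\inf_f\frac12\Bigl(\int f\,d\mu+\int_{-2d}^{2d}\frac{dE}{f}\Bigr).
\]
The infimum is over bounded continuous $f>0$. Thus $\mathcal I$ is upper semicontinuous in $V$. It is also subadditive in $\psi$.

Take a finitely supported $V_0$ and a basis vector $\delta_x$. Split $\delta_x=\psi+\psi_s$ into its a.c. and singular parts for $H_{V_0}$. The vector $\psi$ is real. Let $V,\tau$ be given by Theorem \ref{echo}. The set
\[
\{E\in[-2d,2d]:|e^{2i\tau E}-1|\le\sqrt\delta\}
\]
has Lebesgue measure at most $C\sqrt\delta$. The rest of $[-2d,2d]$ has mass at most $\delta$ for the new spectral measure of $\psi$. By Cauchy--Schwarz, $\mathcal I(\psi,V_0+V)\le C\delta^{1/4}$. Since $\mathcal I(\psi_s,V_0)=0$, semicontinuity gives $\mathcal I(\psi_s,V_0+V)\to0$ as $\delta\to0$. Hence the open sets $\{V:\mathcal I(\delta_x,V)<1/n\}$ are dense in $X_\sigma$. On their intersection over $x$ and $n$ there is no a.c. spectrum.

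Finitely supported potentials have no eigenvalues in $(-2d,2d)$ \cite{IM}. The potentials without eigenvalues in a given closed interval form a $G_\delta$ set \cite{S1}. So, generically, there are no eigenvalues in $(-2d,2d)$. Finally, $X_\sigma\subset\ell^p$ if $\gamma>d/p$, which settles Q2.
\end{proof}

\noindent{\bf Remark.} At distance $r$, a potential of size about $1/r$ can reflect an energy window of width about $1/r$. So we need about $r$ mirrors with disjoint supports, and every window must be steered to its own mirrors. A beam can be kept within an angle of about $r^{-1/2}$, so two angular variables provide enough room. A third one is used to make the potential sensitive to small changes of energy. This is why we assume $d\ge4$.\medskip

Several ingredients have earlier forms. In one dimension, Denisov \cite{D3} assembled potentials from blocks with disjoint spectral windows, where each block acts outside its window only by a phase with kernel $1/(E-E_*)$. We use a phase of this kind as a prism. Focusing appears in \cite{BY}, the final mirror is a potential of von Neumann--Wigner type \cite{NW}, and the category argument above follows \cite{S1}. The control lemma in the Appendix combines a limit formula of Duca and Nersesyan \cite{DN} with the polynomial approximation method of ensemble control \cite{LK}.

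\section{Outgoing waves, sorting of energies, and the proof of Theorem \ref{echo}}

We begin with the geometry of rays. Put $m=2$ for the first weight in \eqref{weights} and $m=3$ for the second, so that $m+1<d$. We use the coordinates
\[
z=|x_1|,\qquad s=-1/z,\qquad \vartheta=(x_2,\dots,x_d)/z,\qquad \vartheta'=(\vartheta_2,\dots,\vartheta_{m+1}).
\]
A {\it shell} is a set $\{r\le z\le2r\}$. All our waves are supported in cones where $z\sim|x|$. For $k\in\T^d$ let
\begin{gather*}
v=\nabla\omega,\qquad \eta=(\omega'')^{-1}v=(\tan k_j)_{j},\qquad \kappa=(\omega'')^{-1}e_d-\frac{\eta_d}{v\cdot\eta}\,\eta,\\
\beta=|v_1|^{-1},\qquad \nu_j=e_j-\frac{v_j}{v_1}e_1,\qquad \alpha=(\beta\,\omega''\nu_i\cdot\nu_j)_{2\le i,j\le d}.
\end{gather*}
Let $\alpha'$ be the block of $\alpha$ with $i,j\le m+1$, and let $G=(\alpha')^{-1}$. Call $k$ {\it regular} if none of the numbers
\begin{equation}\label{regular}
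\sin 2k_j,\quad v\cdot\eta,\quad \det\alpha',\quad G_{jj},\quad \omega''[\kappa],\quad \sum_j\frac{\kappa_j^2}{\cos k_j},\quad \omega(3k)-\omega(k)
\end{equation}
vanishes. These are rational trigonometric functions. They are nonzero when all $k_j$ are small and nonzero, since $\omega''$ is then negative definite and $\kappa\neq0$. So the regular points form an open set of full measure.

At a regular point the kernel of $d\hat v$ is spanned by $\eta$, and $d\omega(\eta)\neq0$. Hence $k\mapsto(\omega,\hat v)$ is a local diffeomorphism. A {\it cell} is a connected open set $P$ that this map sends onto a product $I\times\Sigma$, where $\overline P$ has a neighborhood of regular points on which the map is injective. Let $k(E,x)$ be the inverse map, extended to be homogeneous of degree zero in $x$. Put
\[
S=S_E(x)=x\cdot k(E,x),\qquad T=T_E(x)=|x|/|v(k(E,x))|.
\]
Then $x=Tv$. Differentiating this identity and $\omega(k)=E$, we get
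\begin{equation}\label{geometry}
\begin{gathered}
\nabla S=k,\qquad \partial_ES=T,\qquad \partial_Ek=\frac{\eta}{v\cdot\eta},\\
\partial_ET=-\frac{T}{v\cdot\eta},\qquad \partial_{x_d}k=\frac\kappa T,\qquad \nabla\vartheta_j=\frac{\nu_j}{z}.
\end{gathered}
\end{equation}
To each cell we attach an amplitude $b=T^{-(d-1)/2}\,\tilde b(k(E,x))$ with real $\tilde b\in C_c^\infty(P)$.

Let $\Phi$ be real, with $|\nabla^2\Phi|\le C/r$ and $|\nabla^3\Phi|\le C/r^2$. Taylor's formula gives
\begin{equation}\label{taylor}
\begin{split}
e^{-i\Phi}H_0(Ae^{i\Phi})={}&\omega A-iv\cdot\nabla A-\tfrac i2(\omega'':\nabla^2\Phi)A-\tfrac12\omega'':\nabla^2A\\
&+O\bigl(|\nabla^3A|+r^{-1}|\nabla^2A|+r^{-1}|\nabla A|+r^{-2}|A|\bigr).
\end{split}
\end{equation}
Here $\omega,v,\omega''$ are evaluated at $\nabla\Phi$, and the error involves suprema over the unit ball around $x$. For $\Phi=S$ and $A=b$ the second and third terms cancel, because $\omega'':\nabla^2S=\operatorname{div}(x/T)=(d-1)/T$.

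Now let $u=u(s,\vartheta,\hat x)$. Suppose that in a shell each derivative in $s$, $\vartheta$, $\hat x$ multiplies the bound for $u$ by $\Lambda r$, $\Lambda r^{1/2}$, $\Lambda$, respectively, where $\Lambda\ge1$. Since $v$ is radial, \eqref{geometry} and \eqref{taylor} yield
\begin{equation}\label{parax}
(H_0-E)(bue^{iS})=\frac{be^{iS}}{\beta z^2}\Bigl(-i\partial_s-\frac12\alpha:\nabla_\vartheta^2\Bigr)u+\text{error}.
\end{equation}
The error is at most $C\Lambda^3r^{-3/2}\cdot r^{-(d-1)/2}$ times the bound for $u$. The remainders in \eqref{taylor} and \eqref{parax} are Taylor remainders, so they may be differentiated in $E$.

The operator in \eqref{parax} has simple approximate solutions. Let $y\in\R^m$, let a dot denote $\partial_s$, and take any $\varrho(s)>0$, $c(s)\in\R^m$, $\phi_0(s)\in\R$. Put
\begin{equation}\label{affine}
a=\varrho^{-m/2}g\Bigl(\frac{y-c}{\varrho}\Bigr),\qquad \phi=\frac{\dot\varrho}{2\varrho}G[y-c]+G\dot c\cdot y+\phi_0 .
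\end{equation}
Then $\dot a+\alpha'\nabla\phi\cdot\nabla a+\frac12(\alpha':\nabla^2\phi)a=0$. Therefore, for any $\mathcal U$,
\begin{equation}\label{transport}
\begin{split}
e^{-i\phi}\bigl(-i\partial_s&-\tfrac12\alpha':\nabla_y^2+\mathcal U\bigr)(ae^{i\phi})\\
&=\bigl(\dot\phi+\tfrac12\alpha'[\nabla\phi]+\mathcal U\bigr)a-\tfrac12\alpha':\nabla^2a .
\end{split}
\end{equation}

Next we explain how errors are measured. For a function $F(E,x)$ with compact support in $E$, and $H=H_V$, let
\[
\widehat F(t)=\int e^{-iEt}F\,dE,\quad \|F\|_*=\int_\R\|\widehat F(t)\|_{\ell^2}dt,\quad \langle F\rangle_H=i\int_\R e^{itH}\widehat F(t)\,dt .
\]
Since $H$ is real, the definitions give
\begin{equation}\label{bracket}
\begin{gathered}
\|\langle F\rangle_H\|\le\|F\|_*,\qquad \langle e^{2iE\tau}\overline F\rangle_H=-e^{2i\tau H}\overline{\langle F\rangle_H},\\
\langle(H-E)\Psi\rangle_H=e^{itH}\widehat\Psi(t)\Big|_{t=-\infty}^{t=+\infty}.
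\end{gathered}
\end{equation}
If $F$ is supported in one shell, then Cauchy--Schwarz with the weight $1+t^2/r^2$ and Plancherel's theorem give
\begin{equation}\label{size}
\|F\|_*\le C\Bigl(r\int\sum_x\bigl(|F|^2+r^{-2}|\partial_EF|^2\bigr)dE\Bigr)^{1/2}.
\end{equation}
For general $F$, we call the square root in \eqref{size}, with the sum restricted to a shell, the {\it size} of $F$ in that shell.

\begin{lemma}\label{source}
Consider finite sums
\[
\Psi^0=h(|x|)\sum_Pe^{i\varphi_P}b_Pe^{iS_P}
\]
over cells with disjoint closures, where the $\varphi_P$ are real constants. Put $F^0=(H_{V_0}-E)\Psi^0$. Then $F^0$ has size $O(1/r)$ in each shell, $\|F^0\|_*<\infty$, and the vectors $\langle F^0\rangle_{H_{V_0}}$ are dense in the a.c. subspace of $H_{V_0}$.
\end{lemma}

\begin{proof}
By \eqref{taylor}, $F^0=O(|x|^{-(d+3)/2})$, and a derivative in $E$ costs $C|x|$. This proves the first two claims.

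The phase $S-Et$ is stationary in $E$ exactly when $x=tv(k)$, and $\partial_ET\ne0$. Hence $\|\widehat\Psi^0(t)\|\to0$ as $t\to-\infty$. As $t\to+\infty$, each cell contributes $t^{-d/2}\tilde b(k)e^{i(k\cdot x-t\omega(k))}$ times a smooth nonvanishing function of $k$ with constant argument, up to $o(1)$ in $\ell^2$. Stationary phase in $k$ gives asymptotics of the same form for the free evolution. Thus
\[
\|\widehat\Psi^0(t)-e^{-itH_0}\psi_+\|\to0,
\]
where $\psi_+$ has Fourier transform $\sum_Pe^{i\varphi_P}c_P\tilde b_P$, and each $c_P$ is smooth, nonvanishing, and of constant argument. Such $\psi_+$ are dense in $\ell^2$.

By \eqref{bracket}, $\langle F^0\rangle_{H_{V_0}}=\lim_{t\to+\infty} e^{itH_{V_0}}e^{-itH_0}\psi_+$. The Kato--Rosenblum theorem \cite{RS} says that for a trace class perturbation the wave operator exists and maps onto the a.c. subspace. This finishes the proof.
\end{proof}

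\begin{proof}[Proof of Theorem \ref{echo}]
By Lemma \ref{source}, we may assume that $\psi=\langle F^0\rangle_{H_{V_0}}$. We shall define $V$, and a modification $\Psi$ of $\Psi^0$, in the region $z\ge R$, moving outwards. We write $H=H_{V_0+V}$ and call $(H-E)\Psi$ the {\it residual}.

Fix a small $\delta_1>0$. Fix $g\in C_c^\infty((-1,1)^m)$ with $0\le g\le1$ such that the mean square of $1-g$ over the cube is at most $\delta_1^2$. Let $p_0$ be a large absolute constant and $i_0$ a large integer. For $i\ge1$ put
\begin{equation}\label{param}
\begin{gathered}
M_i=(i+i_0)^4,\qquad B_1=M_1^{-p_0},\qquad B_{i+1}=B_iM_i^{-m},\\
\ell_{i+1}=\frac{\ell_i}{2M_{i+1}},\qquad L_i=M_i\ell_i,\qquad r_i=\frac{M_i^3}{\ell_i^{2}}.
\end{gathered}
\end{equation}
The number $\ell_1$ is chosen below. For large $i_0$ we have
\begin{equation}\label{ratios}
L_{i+1}=\frac{L_i}{2M_i},\qquad 4M_i^2\le\frac{r_{i+1}}{r_i}\le5M_i^2,\qquad B_i\le M_i^{-p_0}.
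\end{equation}

The order of choices is: $\delta_1$ and $g$, then $i_0$, then the data of the first step, then a constant $K$, and finally $R\to\infty$. Constants $C_0$ depend only on $\Psi^0$, and constants $C$ only on $\Psi^0$ and $g$. Constants $C'$ may depend on everything chosen before $K$.\medskip

\noindent{\bf First step: separating the cells.}
Divide the energy axis into intervals $J$ of length $B_1$. On each, take $f_J\in C_c^\infty(J)$ with $0\le f_J\le1$ and $|f_J'|\le C_0M_1/B_1$, equal to $1$ outside a fraction $C_0/M_1$ of $J$. Assign distinct points $c_{P,J}\in[-\frac12,\frac12]^m$ to the pairs $(P,J)$ for which $J$ meets $\omega(\operatorname{supp}\tilde b_P)$. Choose $\ell_0$ so small that the cubes of half-side $M_1\ell_0\le\frac14$ around these points are disjoint. On $\mathcal K=\bigcup\overline P$ take a smooth function $c(k)\in[-\frac12,\frac12]^m$ that equals $c_{P,J}$ when $k\in \overline P$ and $f_J(\omega(k))\ne0$.

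Apply Lemma \ref{control}. It provides $s_0$, $U$, $\varphi^0$, and a solution $u$ that is close to $e^{i\varphi^0}g_k$ at time $s_0$. We can assume that $U$ vanishes for directions outside a small neighborhood of $\hat v(\mathcal K)$. Put
\[
N^2=R\,(s_0+\ell_0^2M_1^{-3}),\qquad \ell_1=\ell_0/N,\qquad \tilde s=N^2(R^{-1}-z^{-1}).
\]
Then $\tilde s=0$ at $z=R$, and $\tilde s=s_0$ at $z=r_1$. The ratio $r_1/R$ does not depend on $R$. For $R\le z\le r_1$ define
\[
V=N^2z^{-2}U(\tilde s,N\vartheta,\hat x),\qquad \Psi=\sum_Pe^{i\varphi_P}b\,u\bigl(\tilde s,N\vartheta;k(E,x)\bigr)e^{iS}.
\]
We have $|V|\le C'/R$. By \eqref{parax}, the residual has size at most $C'R^{-1/2}$.

In the shell $r_1\le z\le2r_1$, put $V=0$ and replace $u$ by
\[
(1-h)u+h\sum_Jf_J\,e^{i\varphi^0}g_k,\qquad h=h(z/r_1-1).
\]
Here $0\le\tilde s-s_0\le\ell_0^2M_1^{-3}$, so $u$ stays within $2\delta_1+CM_1^{-3}$ of $e^{i\varphi^0}g_k$ in $L^2$ of the torus. The variable $N\vartheta$ has period of order $R^{1/2}$ in $x$. Hence, as $R\to\infty$, the sum in \eqref{size} becomes an integral in $x/R$ of an average over the torus. The residual in this shell therefore has size at most
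\begin{equation}\label{err1}
C_0\delta_1+CM_1^{-1/2}+o(1).
\end{equation}

From now on we include $\varphi_P$ in $\varphi^0$. At $z=2r_1$ the wave is a sum of {\it beams}
\begin{equation}\label{beam}
\begin{gathered}
N^{-m/2}f(E)\,b\,\varrho^{-m/2}g\Bigl(\frac{y-c}{\varrho}\Bigr)e^{i(S+\varphi)},\\
\varphi=\varphi^0(k(E,x))+\varphi_1(\hat x)+\xi\varphi_2(\hat x).
\end{gathered}
\end{equation}
Each beam comes with a cell, an energy interval $J$, and a box in the $\vartheta'$-space, which we call its {\it lane}. The interval has midpoint $E_0$ and length $B$, and $\xi=(E-E_0)/B$. The variable $y$ is $\vartheta'$ minus the center of the lane. Different beams have disjoint lanes.

A beam is of {\it generation $i$} if $B=B_i$, $\varrho=\ell_i$, $c=0$, the lane is a cube of half-side $L_i$, and
\begin{gather*}
f\in C_c^\infty(J),\qquad 0\le f\le1,\qquad |f'|\le CM_i/B_i,\\
\|\varphi_1\|_{C^4}+\|\varphi_2\|_{C^4}\le C\sum_{i'<i}M_{i'}^{11}\le CM_i^{12}.
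\end{gather*}
We have produced beams of generation $1$. They satisfy
\begin{equation}\label{mass}
\sum_{\text{beams}}N^{-m}|J|\le C_0 ,
\end{equation}
and subdividing the intervals will not change this sum.\medskip

\noindent{\bf Second step: passing to the next generation.}
Suppose that at $z=2r_i$ the wave consists of beams of generation $i$, and that
\begin{equation}\label{hyp}
B_ir_i\ge KM_i^{p_0}.
\end{equation}
We shall continue $V$ and $\Psi$ to $z=2r_{i+1}$ so that each beam splits into $M_i^m$ beams of generation $i+1$. In this region we shall have
\begin{equation}\label{round}
|V|\le CM_i^{37}/|x|,\qquad \sum_{\text{shells}}(\text{size of the residual})\le CM_i^{-1/2}.
\end{equation}

Write $M=M_i$ and $L=L_i$. Let $r$ be the inner radius of the current shell, and let $B\in[B_iM^{-3},B_i]$ be the current length of $J$. For one beam, we write $F=\OO(e)$ if $F$ vanishes unless $E\in J$ and $x$ is within distance $1$ of the beam, and
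\[
|F|+r^{-1}|\partial_EF|\le Ce\,(N\varrho)^{-m/2}r^{-(d-1)/2}.
\]
We always have $r\varrho\ge1$, so each slice $z=\text{const}$ of a beam contains $O(r^{d-1}\varrho^m)$ lattice points. By \eqref{mass}, a residual that is $\OO(e/r)$ for every beam has size at most $Ce$.

Below, $c_0$ denotes absolute exponents that do not depend on $p_0$. Call a term {\it negligible} if it is
\[
\OO\bigl(M^{c_0}(B^{1/2}+C'(Br)^{-1/2})/r\bigr).
\]
By \eqref{ratios} and \eqref{hyp}, such a term is $\OO(1/(Mr))$ once $p_0$ and $K$ are large. For all amplitudes below, \eqref{parax} applies with $\Lambda=CM^{c_0}+C'$, so its error is negligible. A derivative in $E$ costs $CM^{c_0}/B+C'\le Cr$ on the amplitudes and $Cr$ on $e^{iS}$. Thus the bounds for $\partial_EF$ follow along with those for $F$.

We evaluate $\alpha'$, $G$ and $\beta$ at $k(E_0,x)$, which causes a negligible error. Each potential is cut off by a smooth function $\chi_1$, supported in the lane and in the directions $\Sigma$ of the cell, and equal to $1$ on the beam. So each beam meets only its own potential.

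We use four operations, each occupying one shell. In (b)--(d) we shall have $r\sim r_i$, so that $rL^2\sim M^5$ and $r\ell_{i+1}^2\sim M$. There $h$ stands for $h(z/r-1)$, viewed as a function of $s$.\smallskip

\noindent{\it (a) Free flight.} Keep \eqref{beam} and put $V=0$. By \eqref{parax}, the residual is $\OO(r^{-2}\varrho^{-2})$ up to negligible terms. This is $\OO(1/(Mr))$.\smallskip

\noindent{\it (b) Compression.} Use \eqref{affine} with $c=0$, $\phi_0=0$ and $\varrho=(1-h)\ell_i+h\ell_{i+1}$. That is, multiply \eqref{beam} by $e^{i\phi}$. Take
\[
V=-\frac{\chi_1}{\beta z^2}\,\frac{\ddot\varrho}{2\varrho}\,G[y].
\]
The first term on the right of \eqref{transport} vanishes, so the residual is $\OO(1/(Mr))$. Also $|V|\le CM^6/r$. At the exit, $\phi=0$ and $\varrho=\ell_{i+1}$.\smallskip

\noindent{\it (c) Cutting.} Divide $J$ into $M$ equal intervals. On each, let $\xi'\in[-\frac12,\frac12]$ be the new variable $\xi$. Take a smooth cutoff $\zeta_l$, supported in $|\xi'|\le\frac12-\frac2M$ and equal to $1$ for $|\xi'|\le\frac12-\frac3M$. Put $V=0$ and replace $f$ by $(1-h)f+hf\sum_l\zeta_l$. The new term in the residual is $\OO(1/r)$, and it is supported on a fraction $6/M$ of $J$. Its size is at most $CM^{-1/2}$.\smallskip

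\noindent{\it (d) Prism.} Let $\varrho=\ell_{i+1}$, $2\le j\le m+1$, and $L/M\le|\lambda|\le L$. We move the center by an amount that depends on the energy:
\[
c(s)=\xi(\lambda_0+\lambda h)e_j .
\]
Take a smooth cutoff $\chi(s)$, supported inside the shell and equal to $1$ on $\operatorname{supp}\dot h$. Define
\begin{gather*}
q_0=-\frac{\lambda^2G_{jj}\int\dot h^2ds}{2\int\chi^2ds},\qquad \Xi=\pm M^6,\\
q=\chi^2\bigl(\Xi q_0-\lambda\ddot h\,Ge_j\cdot y\bigr),\qquad Q=\frac{\chi_1^2\,q}{\beta z^2}.
\end{gather*}
Since $|q_0|\sim\lambda^2r^2$ and $|y|\le CL$, the term $\Xi q_0$ dominates in $q$. So $Q$ has constant sign, and $|Q|\le CM^{11}/r$.

Suppose for a moment that the energy-dependent potential $\mathcal U=q(\xi+\xi^2/\Xi)$ were available. Use \eqref{affine} with $\phi_0=0$ at the entrance and
\[
\dot\phi_0=-\xi\,\Xi q_0\chi^2-\xi^2\bigl(q_0\chi^2+\tfrac12\lambda^2G_{jj}\dot h^2\bigr).
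\]
Then
\[
\dot\phi+\tfrac12\alpha'[\nabla\phi]+\mathcal U=-\xi^2\,\Xi^{-1}\lambda\ddot h\,Ge_j\cdot y=O(r/M).
\]
Write $Ae^{iS}$ for \eqref{beam} multiplied by $e^{i\phi}$. By \eqref{parax} and \eqref{transport},
\begin{equation}\label{ideal}
\bigl(H_0+Q(\xi+\xi^2/\Xi)-E\bigr)(Ae^{iS})=\OO(1/(Mr)).
\end{equation}
By the choice of $q_0$, the $\xi^2$ term of $\phi_0$ vanishes at the exit. The only lasting change of phase is therefore an addition of order $M^{11}$ to $\varphi_2$.

We now imitate $\mathcal U$ by a true potential. Put
\[
E_*=E_0+\Xi B,\qquad \theta^2=\frac{M^{50}}{Br},\qquad \Theta(x)=S_{E_*}(x+\theta re_d)-S_{E_*}(x).
\]
Let $k_n=\nabla(S+n\Theta)$ and $\Delta_n=\omega(k_n)-E$. By Lemma \ref{detune},
\[
\Delta_1=D(x)B(\xi-\Xi)\bigl(1+O(M^6B)\bigr),\qquad |D|\sim|\Delta_{-1}|\sim|\Delta_2|\sim\theta^2,
\]
where $D=\partial_E\Delta_1|_{E=E_*}$ has constant sign, determined by the cell. Choose the sign of $\Xi$ so that $DQ\ge0$, and set
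\[
w=|\Xi|\sqrt{DBQ},\qquad V=-\Xi Q+2w\cos\Theta .
\]
The function $w$ is smooth, and $|V|\le CM^{37}/r$. As the wave we take
\begin{gather*}
\sum_{n=-1}^2A_ne^{i(S+n\Theta)},\qquad\text{where}\\
A_0=A,\qquad A_{\pm1}=-\frac{wA}{\Delta_{\pm1}},\qquad A_2=-\frac{wA_1}{\Delta_2}.
\end{gather*}
Since $|w/\Delta_1|^2\sim|Q/(DB)|\le CM^{-39}$, we have $A_1=\OO(M^{-19})$. Also $A_{-1},A_2=\OO(B)$. These three corrections vanish near both ends of the shell.

Define $\mathcal L_n$ by
\[
(H_0-E)(Ye^{i(S+n\Theta)})=e^{i(S+n\Theta)}(\Delta_nY+\mathcal L_nY).
\]
The terms $wA_{-1}$ and $wA_2$ are negligible. Apart from them, the coefficients of $e^{i(S+n\Theta)}$ in the residual are
\[
\bigl(\mathcal L_0-\Xi Q-w^2/\Delta_1\bigr)A\quad(n=0),\qquad(\mathcal L_n-\Xi Q)A_n\quad(n=1,-1,2).
\]
For $n=0$ we have, up to a negligible contribution,
\[
-\Xi Q-\frac{w^2}{\Delta_1}=Q\,\frac{\Xi\xi}{\Xi-\xi}=Q\Bigl(\xi+\frac{\xi^2}{\Xi}\Bigr)+O\Bigl(\frac1{Mr}\Bigr).
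\]
So \eqref{ideal} applies.

For $n\ne0$ we use \eqref{taylor}. Apart from negligible terms, the following factors multiply the bound for $A_n$. The potential $\Xi Q$ gives $CM^{17}/r$. The terms of order zero and two in $\mathcal L_n$ give $CM^5/r$. In $v(k_n)\cdot\nabla A_n$, the derivative in $s$ gives $CM^{11}/r$. Each of these contributes $\OO(1/(Mr))$.

It remains to treat the angular derivatives in $v(k_n)\cdot\nabla A_n$. The derivative in $\hat x$ is negligible, because the nonradial part of $v(k_n)$ is $O(\theta)$. The derivative in $y$ costs $M^{c_0}r^{-1/2}$ times the velocity across the lane. By Lemma \ref{detune}, that velocity is $O(\theta M^6B)$ for $n=1$. For $n=-1,2$ it is $O(\theta)$, but then $A_n=\OO(B)$. In all cases we get
\[
\OO(M^{c_0}\theta Br^{-1/2})=\OO(M^{c_0+25}B^{1/2}/r),
\]
which is negligible. So the residual of the prism is $\OO(1/(Mr))$.\smallskip

We combine the operations as follows. First compress. Then, for each $j=2,\dots,m+1$ in turn, do three things.
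\begin{enumerate}
\item Apply a prism with $\lambda_0=0$ and $\lambda=L$. The center moves to $\xi Le_j$.
\item Cut. The $M$ pieces lie in disjoint slabs of half-width $L/(2M)=L_{i+1}$ in the variable $\vartheta_j$. Each piece stays at distance at least $3\ell_{i+1}$ from the boundary of its slab. Intersect the old lane with these slabs to get the new lanes.
\item In each new lane, apply a prism with $\lambda_0=L/M$ and $\lambda=-L/M$. The center returns to $c=0$.
\end{enumerate}
This takes $3m+1\le10$ shells and produces beams of generation $i+1$. Free flight through $O(\log M)$ further shells brings them to $z=2r_{i+1}$. This proves \eqref{round}.\medskip

\noindent{\bf Third step: choosing the last generation.}
By \eqref{ratios},
\[
4M_i^{2-m}\le \frac{B_{i+1}r_{i+1}}{B_ir_i}\le5M_i^{2-m}.
\]
Moreover, $B_1r_1$ is a fixed multiple of $R$. For large $R$ we have $i+i_0\le\log r_i$, so that $M_i\le\log^4r_i$.

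If $m=2$, then \eqref{hyp} holds for all $i$ when $R$ is large. We stop at generation $n=\lfloor R\rfloor$. Since $\log(B_nr_n)=O(n)$ and $r_n\ge n!$, we get $B_nr_n=r_n^{o(1)}$.

If $m=3$, then $B_ir_i$ decreases to zero. We stop at the last $n$ for which \eqref{hyp} holds. Then
\[
B_nr_n\le KM_{n+1}^{p_0+1}\le CK\log^{4p_0+4}r_n .
\]

In both cases, writing $r=r_n$ and $B=B_n$, we have $1\le Br\le r^{o(1)}$ and $M_n=r^{o(1)}$ as $R\to\infty$.\medskip

\noindent{\bf Fourth step: the mirror.}
Let $\tau=C_0r$, with $C_0$ so large that $T\ge\tau-r$ implies $z\ge4r$ in every cell. For a beam of generation $n$ put
\begin{gather*}
\Phi=S+\varphi-E\tau,\qquad \Phi_0=\Phi|_{E=E_0},\qquad t(x)=\partial_E\Phi|_{E=E_0},\\
\epsilon=B^2r\log^4r=r^{-1+o(1)} .
\end{gather*}
The function $\varphi$ is homogeneous of degree zero in $x$. Together with \eqref{hyp}, this gives $|t-T_{E_0}+\tau|\le r$, $|\nabla t|\le C$, and $v\cdot\nabla t=1+O(B)$. Since $\varphi-\varphi^0$ is affine in $E$, we also have
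\begin{equation}\label{mismatch}
\Phi-\Phi_0=(E-E_0)\,t+O(B^2r).
\end{equation}

Let $Y$ be the beam in free flight, multiplied by the damping factor
\[
e^{-h(\epsilon t)\log r}\bigl(1-h(\epsilon t-1)\bigr).
\]
Thus $Y=0$ for $t\ge2/\epsilon$. Define
\[
\rho=\epsilon\,h'(\epsilon t)\log r,\qquad W_+=-i\chi_1\rho\,e^{2i\Phi_0},\qquad Y_3=-\frac{W_+Y}{\omega(3k)-E}.
\]
The denominator is bounded away from zero by \eqref{regular}. For $z\ge2r$, let $\Psi$ be the sum of $Y+Y_3$ over all beams. Sum $W_+$ over the beams as well, and take $W=W_++\overline{W_+}$ as the last piece of $V$. Now $V$ and $\Psi$ are finitely supported in $x$, and
\[
|W|\le C(Br)^2r^{-1}\log^5r .
\]
This bound, \eqref{round} and the third step show that $\|V\|_\sigma\to0$ as $R\to\infty$, provided $p_1>\max(148,8p_0+13)$.

Put
\[
Z=\Psi+e^{2iE\tau}\overline\Psi,\qquad F=(H-W-E)\Psi+W_+Z .
\]
Since $e^{2iE\tau}\overline Z=Z$, we have
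\begin{equation}\label{standing}
(H-E)Z=F+e^{2iE\tau}\overline F .
\end{equation}
Before the mirror, $F$ is the residual that we have already estimated. In the layer $0\le t\le2/\epsilon$, formula \eqref{taylor} gives
\begin{align*}
(H_0-E)Y&=i\rho Y+\OO\bigl(1/(M_nr)\bigr)+\OO(r^{-3/2+o(1)}),\\
(H_0-E)Y_3&=-W_+Y+\OO(r^{-3/2+o(1)}).
\end{align*}
The terms that contain both $W_+$ and $Y_3$ are $\OO(r^{-2+o(1)})$. The amplitude in \eqref{beam} is real, so by \eqref{mismatch} the remaining part of $F$ is
\[
i\rho Y+W_+e^{2iE\tau}\overline Y=i\rho\bigl(1-e^{2i(\Phi_0-\Phi)}\bigr)Y=\OO(B\log r).
\]
It is supported on a fraction $O(1/(\epsilon r))$ of the beam. Hence its size is at most
\[
CBr\,(\epsilon r)^{-1/2}\log r=C/\log r .
\]

We have $F=F^0$ for $z<R-1$, and the rest of $F^0$ has norm $\|\cdot\|_*$ of order $1/R$. Adding \eqref{err1}, \eqref{round} and the last bounds, and using $\sum_iM_i^{-1/2}\le1/i_0$, we get
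\[
\|F-F^0\|_*\le C_0\delta_1+C/i_0+o(1).
\]
By dominated convergence, $\langle F^0\rangle_H\to\psi$ as $R\to\infty$. So we can choose $\delta_1$, then $i_0$, and then $R$, in such a way that $\|V\|_\sigma\le\delta$ and the vector $\psi'=\langle F\rangle_H$ satisfies $\|\psi'-\psi\|\le\delta/2$.

Finally, $Z$ is smooth and compactly supported in $E$, and finitely supported in $x$. Hence $\widehat Z(t)\to0$ as $t\to\pm\infty$. Applying \eqref{bracket} to \eqref{standing}, we obtain $\psi'=e^{2i\tau H}\overline{\psi'}$. Therefore $\|e^{-2i\tau H}\psi-\overline\psi\|\le\delta$.
\end{proof}

\section{Appendix}

It remains to prove the two lemmas used in the second and first steps.

\begin{lemma}\label{detune}
Fix a cell. Let $x$ lie in a shell, with $\hat x$ in a compact subset of $\Sigma$, and let $E,E_*$ lie in a compact subset of $I$. Put
\[
\Theta=S_{E_*}(x+\theta re_d)-S_{E_*}(x),\quad k_n=\nabla(S_E+n\Theta),\quad \Delta_n=\omega(k_n)-E .
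\]
If $\theta$ and $|E-E_*|$ are small, then
\[
\frac{\Delta_1}{\theta^2(E-E_*)},\qquad\frac{\Delta_{-1}}{\theta^2},\qquad\frac{\Delta_2}{\theta^2}
\]
are smooth functions of $(x/r,E,E_*,\theta)$, bounded away from zero. Moreover, $v(k_n)=x/T_E+O(\theta)$ for $|n|\le2$, and
\[
v(k_1)\cdot\nu_j=O(\theta|E-E_*|),\qquad 2\le j<d,
\]
where $\nu_j=z\nabla\vartheta_j$.
\end{lemma}

\begin{proof}
By \eqref{geometry}, $\nabla\Theta=\theta r\kappa/T_{E_*}+O(\theta^2)$, with $\kappa$ taken at $k(E_*,x)$. Note that $\kappa\cdot x=0$. With $v$ and $\omega''$ taken at $k(E,x)$, we have
\[
\frac{\Delta_n}{|v|}=n\,\hat x\cdot\nabla\Theta+\frac{n^2}{2|v|}\,\omega''[\nabla\Theta]+O(\theta^3).
\]
Thus $\Delta_n/\theta^2$ is smooth. At $E=E_*$ we have $k_1=k(E_*,x+\theta re_d)$, so $\Delta_1=0$. At this energy it follows that
\[
\Delta_n=\tfrac12(n^2-n)\,\omega''[\nabla\Theta]+O(\theta^3).
\]
Since $\omega''[\kappa]\ne0$, this proves the claim for $n=-1,2$.

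The term $\hat x\cdot\nabla\Theta$ does not depend on $E$. By \eqref{geometry}, $\partial_E|v|=|v|/(v\cdot\eta)$ and
\[
\partial_E\frac{\omega''_{jj}}{|v|}=\frac{2}{|v|\,(v\cdot\eta)\cos k_j}.
\]
Therefore
\[
\partial_E\Delta_1\big|_{E=E_*}=\frac{\theta^2r^2}{T_{E_*}^2\,(v\cdot\eta)}\sum_j\frac{\kappa_j^2}{\cos k_j}+O(\theta^3).
\]
By \eqref{regular}, this proves the claim for $n=1$.

The formula for $v(k_n)$ follows from $\nabla\Theta=O(\theta)$. At $E=E_*$, the vector $v(k_1)$ is parallel to $x+\theta re_d$, which is orthogonal to $\nu_j$ for $j<d$. For all $E$ we have $v(k_1)\cdot\nu_j=(v(k_1)-v(k_0))\cdot\nu_j$, and the derivative of this expression in $E$ is $O(\theta)$. The last claim follows.
\end{proof}

In the next lemma, $\mathbb Y=\R^{d-1}/2\Z^{d-1}$ carries normalized measure, and $y'$ denotes the first $m$ coordinates of $y\in\mathbb Y$. Functions supported in $(-1,1)^m$ are extended periodically.

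\begin{lemma}\label{control}
Let $\mathcal K$ be a compact set of regular points. Let $c:\mathcal K\to[-\frac12,\frac12]^m$ be smooth, let $0<\ell_0\le\frac14$, and let $g\in C_c^\infty((-1,1)^m)$ satisfy $\|g(y')-1\|_{L^2(\mathbb Y)}\le\delta_1$. Put
\[
g_k(y)=\ell_0^{-m/2}g\bigl((y'-c(k))/\ell_0\bigr).
\]
There are $s_0>0$, a real $U\in C_c^\infty((0,s_0)\times\mathbb Y\times\mathbb S^{d-1})$, and a smooth real function $\varphi^0(k)$ with the following property. The solution $u(s,y;k)$ of
\begin{equation}\label{ensemble}
i\partial_su=-\tfrac12\alpha(k):\nabla_y^2u+\beta(k)\,U(s,y,\hat v(k))\,u,\qquad u|_{s\le0}=1,
\end{equation}
satisfies $\|u(s_0,\cdot\,;k)-e^{i\varphi^0(k)}g_k\|_{L^2(\mathbb Y)}\le2\delta_1$ for all $k\in\mathcal K$.
\end{lemma}

\begin{proof}
Let $\mathcal A=-\frac12\alpha:\nabla^2$. Consider the propagators of \eqref{ensemble} from time $0$ to $s_0$, for all $s_0$ and $U$, multiplied by factors $e^{i\varphi(k)}$ with real $\varphi\in C(\mathcal K)$. These are strongly continuous families of unitary operators indexed by $k$. Let $\mathcal S$ be the set of unitary families that are their strong limits, uniformly in $k$. It is a closed semigroup, and it contains $e^{-is\mathcal A}$ for $s\ge0$. Using short pulses, we see that it also contains $e^{i\beta U_0(y,\hat v)}$ for every smooth real $U_0$.

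Let $\mathcal F$ be the set of real $f\in C(\mathcal K)$ such that $e^{if(k)\chi(y)}\in\mathcal S$ for all smooth real $\chi$. This is a closed linear space. It contains $\beta$ times any polynomial in $\hat v$. For $f\in\mathcal F$ and $s\downarrow0$,
\begin{align*}
e^{-if\chi/\sqrt s}e^{-is\mathcal A}e^{if\chi/\sqrt s}&=\exp\bigl(-\tfrac i2\alpha[-i\sqrt s\,\nabla+f\nabla\chi]\bigr)\\
&\longrightarrow\exp\bigl(-\tfrac i2f^2\alpha[\nabla\chi]\bigr).
\end{align*}
The convergence follows from Duhamel's formula on smooth functions. So the limit belongs to $\mathcal S$.

Take a smooth real $\chi$, a constant $C>\max\chi$, a vector $n\in\Z^{d-1}$, and an integer $l\ge1$. Apply the last formula to the real and imaginary parts of
\[
(\pi l)^{-1}\sqrt{2(C-\chi)}\,e^{i\pi l\,n\cdot y},
\]
multiply the results, and let $l\to\infty$. We get $\exp(-if^2\alpha[n](C-\chi))\in\mathcal S$. Scalar phases are allowed, so $f^2\alpha[n]\in\mathcal F$. Polarizing in $f$ and in $n$, we find that $\mathcal F$ is invariant under multiplication by each function
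\[
\beta\alpha_{ij}=-\frac{2}{v_1^2}\Bigl(\delta_{ij}\cos k_j+\frac{v_iv_j}{v_1^2}\cos k_1\Bigr).
\]

These functions, together with $\hat v$, separate regular points. Indeed, an off-diagonal entry determines $\cos k_1/(1-\cos^2k_1)$, and hence $\cos k_1$. Then $\hat v$ determines all $\sin k_j$, and the diagonal entries determine all $\cos k_j$. By the Stone--Weierstrass theorem, $\mathcal F$ contains every real continuous function. Hence $e^{i\Phi}\in\mathcal S$ for every real $\Phi\in C(\mathcal K\times\mathbb Y)$. By Trotter's product formula, $\mathcal S$ contains the propagator of $\mathcal A+\mathcal U(s,y,k)$ for every smooth real $\mathcal U$, with arbitrary dependence on $k$.

Now use \eqref{affine} in the variable $y'$ on a time interval $[0,s_1]$. With $h=h(s/s_1)$, take width $\varrho=1-h+h\ell_0$, center $hc(k)$, and $\phi_0=0$. The support of $a$ stays in a compact subset of $(-1,1)^m$. Take a smooth periodic $\mathcal U$ that equals $-\dot\phi-\frac12\alpha'[\nabla\phi]$ on that subset. By \eqref{transport}, the residual is bounded in $L^2$ independently of $s_1$. So the corresponding propagator maps $g(y')$ to $g_k+O(s_1)$, and it maps $1$ to within $\delta_1+O(s_1)$ of $g_k$.

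Take $s_1$ small, and approximate this element of $\mathcal S$ by a propagator of \eqref{ensemble} times a phase. Approximating the phase by a smooth one completes the proof.
\end{proof}

\end{document}
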